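\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\Q{\mathbb Q}
\def\ls{\leqslant}
\def\gs{\geqslant}
\def\se{\subseteq}
\DeclareMathOperator{\rad}{rad}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[On cubic Diophantine representations]
{On cubic Diophantine representations over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hilbert's tenth problem, cubic equations, Diophantine sets,
universal pairs.}

\begin{abstract}
By the work of Davis, Putnam, Robinson and Matiyasevich and a reduction of
Skolem, every recursively enumerable subset of $\Z^n$ is the projection of the
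set of integer zeros of a polynomial of degree four. In this paper we prove
that the degree four is best possible for all large $n$: no cubic polynomial,
in any number of integer unknowns, defines an infinite subset of
$\{(x,x^2,\ldots,x^n):x\in\Z\}$. More generally, if a set defined by a cubic
equation has $o(r)$ points in each ball of radius $r$, then it lies in finitely
many affine subspaces whose dimensions are bounded by an absolute constant. The
key step is to follow a polynomial curve through a known solution along which
the equation becomes a problem on sums of squares.
\end{abstract}
\maketitle

\section{Introduction}

Hilbert's Tenth Problem concerns algorithms for deciding whether a polynomial
with integer coefficients has an integer zero. A set $S\se\Z^n$ is
\emph{Diophantine} if there is a polynomial $F$ with integer coefficients such
that, for all $a\in\Z^n$,
\begin{equation}\label{eq:rep}
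 a\in S\iff\exists z_1\in\Z\ldots\exists z_m\in\Z\,[F(a,z_1,\ldots,z_m)=0].
\end{equation}
Matiyasevich \cite{M70}, completing the work of Davis, Putnam and Robinson
\cite{DPR}, proved that all r.e.\ (recursively enumerable) sets are
Diophantine. Hence the desired algorithm does not exist.

The complexity of \eqref{eq:rep} is measured by the number $m$ of unknowns and
by the total degree $\delta$ of $F$. For r.e.\ subsets of
$\N=\{0,1,2,\ldots\}$, Z.-W. Sun \cite{Sun26} recently showed that nine integer
unknowns suffice. As reported in \cite{SunQ}, Sun and Xie have since lowered
this to five.

As for the degree, Skolem \cite{Sk} showed that one can always take
$\delta\ls4$ by adding unknowns. With unknowns in $\N$, Jones \cite{J82}
obtained the universal pair $(\delta,m)=(4,58)$, and Sun \cite{Sun26} obtained
$(4,47)$. On the other hand, Siegel \cite{Si} gave an algorithm for quadratic
equations, so the degree two is not enough. Only the degree three lies between
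these results (cf.\ \cite{J82,M93}).

We call $S\se\Z^n$ \emph{cubic} if \eqref{eq:rep} holds for some $m$ and some
$F$ whose total degree in $a,z_1,\ldots,z_m$ is at most three. No bound is
imposed on $m$, on the coefficients, or on the size of the solutions. Put
\[
 \Gamma_n=\{(x,x^2,\ldots,x^n):\ x\in\Z\}.
\]
This set is defined by the quartic equation
$\sum_{i=1}^{n-1}(a_{i+1}-a_1a_i)^2=0$, with no unknowns at all.

Our main result is as follows.

\begin{theorem}\label{Th1.1}
There is an absolute constant $d$ such that, for every $n\gs d$, no infinite
subset of $\Gamma_n$ is cubic.
\end{theorem}

Thus Skolem's reduction cannot be improved, even for systems of quadratic
equations.

\begin{corollary}\label{Cor1.1}
Let $n\gs d$. The least $\delta$ such that every r.e.\ subset of $\Z^n$ has a
representation \eqref{eq:rep} of total degree at most $\delta$ is $4$. In
particular, no pair $(3,m)$ is universal over $\Z$ for relations in $n$ integer
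inputs. Moreover, the cubic subsets of $\Z^n$ are not closed under
intersection.
\end{corollary}

Theorem \ref{Th1.1} comes from a general restriction on cubic sets. We call
$S\se\Z^n$ \emph{sparse} if
\[
 \sup_{c\in\mathbb R^n}\#\{a\in S:\ |a-c|\ls r\}=o(r)\quad(r\to\infty).
\]

\begin{theorem}\label{Th1.2}
There is an absolute constant $d$ such that every sparse cubic set is contained
in a finite union of affine subspaces of dimension less than $d$.
\end{theorem}

The same $d$ serves in both theorems. It depends neither on $n$ nor on the
number of unknowns.

\begin{corollary}\label{Cor1.2}
Let $A\se\Z$ be an infinite set with $O(\log r)$ elements in each interval of
length $r\gs2$, such as the set of powers of two or the set of Fibonacci
numbers. Then $A^n$ is not cubic for any $n\gs d$.
\end{corollary}

The closest earlier work is that of Davenport and Lewis \cite{DL} and Watson
\cite{W}, who solved non-homogeneous cubic equations in many variables under
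conditions on the cubic part. The idea of restricting a cubic polynomial to
translates of a linear space on which its cubic part vanishes, so that it
becomes quadratic, is classical and is used in that work. We obtain such spaces
from a theorem of Birch \cite{B}. What is needed in addition here is to treat
every cubic part, however degenerate, and to control the projections of the
solutions that we construct.

We should state the limits of these results. They do not lower the number of
unknowns. They do not settle whether the solvability of cubic equations is
decidable, or whether $(3,m)$ can be universal for a single input, which is the
setting of \cite{J82,Sun26}. They also require the inputs and the unknowns to
range over $\Z$. Indeed, Theorem \ref{Th1.2} is false over $\N$ (see Remark
\ref{rem:N}).

Throughout, vector spaces, forms and polynomials are defined over $\Q$. For a
quadratic form $q$, we write $q(u,v)$ for the symmetric bilinear form with
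$q(u,u)=q(u)$, and $\rad q$ for its radical. The notation $q\gs0$ means that
$q$ is positive semidefinite. In that case $q(u)=0$ implies $u\in\rad q$.

Section \ref{sec:prep} collects some facts about forms, and Section
\ref{sec:curves} gives two ways of producing many solutions from one. Sections
\ref{sec:irr} and \ref{sec:red} apply them according to the factorization of
the cubic part. The theorems and their corollaries are proved in Section
\ref{sec:final}.

\section{Some lemmas on quadratic and cubic forms}\label{sec:prep}

We need three classical results.

\begin{lemma}\label{lem:classical}
{\rm(i)} An indefinite quadratic form in at least five variables has a
nontrivial rational zero.

{\rm(ii)} For each $k\gs1$ there is an integer $b(k)\gs k$ such that every
cubic form in at least $b(k)$ variables vanishes on a subspace of dimension $k$.

{\rm(iii)} If a cubic form $C$ is irreducible over $\Q$, then there is a
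two-dimensional subspace on which $C$ has no nontrivial rational zero.
\end{lemma}

\begin{remark}
Part (i) is Meyer's theorem \cite[Chapter IV]{Se1}, and part (ii) is due to
Birch \cite{B}. For part (iii), choose coordinates $(z_1,z')$ in which the
coefficient of $z_1^3$ is nonzero. By Gauss' lemma and Hilbert's irreducibility
theorem \cite[Chapter 3]{Se2}, $C(z_1,c)$ is irreducible in $\Q[z_1]$ for some
rational vector $c$. Take the span of $(1,0)$ and $(0,c)$.
\end{remark}

\begin{lemma}\label{lem:squares}
Let $q$ be a positive definite quadratic form on a subspace $Y\se\Q^M$ with
$\dim Y\gs8$. Then there are $e_1,\ldots,e_5\in Y\cap\Z^M$ and a positive
integer $D$ such that
\[
 q(y_1e_1+\cdots+y_5e_5)=D(y_1^2+\cdots+y_5^2).
\]
\end{lemma}

\begin{proof}
Applying Lemma \ref{lem:classical}(i) to $q(y)-w^2$, we see that a positive
definite form in at least four variables represents $1$ over $\Q$. Passing to
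orthogonal complements, we obtain five orthonormal vectors. It remains to
multiply them by a common denominator.
\end{proof}

\begin{lemma}\label{lem:pencil}
Let $q_1,q_2$ be quadratic forms on a space of dimension at least $12k+4$. Then
there is a nonzero pair $(\alpha,\beta)\in\Q^2$ such that
$\alpha q_1+\beta q_2$ vanishes on a subspace of dimension $k$.
\end{lemma}

\begin{proof}
Choose linearly independent vectors $v_1,\ldots,v_{4k+2}$ which are pairwise
orthogonal for both forms. This is possible, since after $j\ls4k+1$ choices the
orthogonality conditions leave a space of dimension at least $12k+4-2j>j$. On
the span of these vectors, $\alpha q_1+\beta q_2$ is diagonal with entries
$\alpha q_1(v_i)+\beta q_2(v_i)$.

If $k$ of the points $(q_1(v_i),q_2(v_i))$ lie on one line through the origin,
we can make the corresponding entries vanish. Suppose that this is not the
case. Then the number $n'$ of nonzero points is at least $3k+3$. Turn
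$(\alpha,\beta)$ through half a circle, starting from a generic position. The
number of positive entries passes from some $\nu$ to $n'-\nu$, by steps of size
at most $k-1$. So for some rational $(\alpha,\beta)$ there are at least
$(n'-k+1)/2\gs k+2$ entries of each sign. By Lemma \ref{lem:classical}(i) we
can now split off $k$ hyperbolic planes in succession, and these contain the
desired subspace.
\end{proof}

\begin{lemma}\label{lem:convex}
Let $\Psi$ be a polynomial of degree at most two on a space $V$, with quadratic
part $q$, and let $y_0\in V$. Suppose that there is no $e\in V$ with
$\Psi(y_0+se)\to-\infty$ as $s\to+\infty$. Then $q\gs0$, and $\Psi$ is
invariant under translations by $\rad q$. If $q\ne0$, then some nonzero linear
form is bounded on the set of zeros of $\Psi$.
\end{lemma}

\begin{proof}
Clearly $q\gs0$. Using $\pm e$ with $e\in\rad q$, we see that the linear part
of $\Psi$ vanishes on $\rad q$. Hence $\Psi(y)=q(y-y^*)+c$ for some $y^*\in V$
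and $c\in\Q$. If $q(e)\ne0$, then the linear form $y\mapsto q(e,y)$ is nonzero,
and it is bounded on the zeros of $\Psi$ by the Cauchy--Schwarz inequality.
\end{proof}

\section{Solutions along polynomial curves}\label{sec:curves}

In Sections \ref{sec:curves}--\ref{sec:red}, we fix a polynomial
$F\in\Q[z_1,\ldots,z_M]$ of degree at most three and an affine map
$\pi:\Z^M\to\Z^n$, whose linear part we denote by $\pi_0:\Q^M\to\Q^n$. Put
\[
 \Sigma=\{z\in\Z^M:\ F(z)=0\}\quad\text{and}\quad d=b(172)+1.
\]
We assume that
\begin{equation}\label{eq:standing}
 \pi(\Sigma)\ \text{is sparse}\quad\text{and}\quad
 \operatorname{rank}\pi_0\gs d.
\end{equation}
A subspace of $\Q^M$ is \emph{visible} if $\pi_0$ is injective on it. By
\eqref{eq:standing}, there is a visible subspace of dimension $d$.

A subset of $\Z^M$ is \emph{flat} if it is contained in finitely many rational
affine hyperplanes. A polynomial over $\Q$ has bounded denominators on $\Z^M$.
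So if it is bounded on a subset of $\Z^M$, then it takes only finitely many
values there. In particular, a set on which a nonconstant affine function is
bounded is flat. Our aim is to show that $\Sigma$ is flat.

Let $C$ and $Q$ be the cubic and quadratic parts of $F$. We have
\begin{equation}\label{eq:taylor}
 F(z+y)=F(z)+L_z(y)+Q_z(y)+C(y),
\end{equation}
where $L_z$ is a linear form whose coefficients have degree at most two in $z$,
and
\[
 Q_z=Q+C_z\quad\text{with}\quad
 C_z(y)=\sum_{i=1}^Mz_i\frac{\partial C}{\partial y_i}(y).
\]
Note that the quadratic form $C_z$ depends linearly on $z$.

\begin{lemma}\label{lem:definite}
Let $p\in\Sigma$, and let $Y$ be a visible subspace of dimension $14$ on which
$C$ vanishes. Then $Q_p$ is definite on some subspace of $Y$ of dimension $13$.
\end{lemma}

\begin{proof}
Take a subspace $Y'\se Y$ of dimension $13$ on which $L_p$ vanishes. If $Q_p$
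is not definite on $Y'$, then it is degenerate or indefinite there. In either
case it has a nonzero zero $y\in Y'\cap\Z^M$, by Lemma \ref{lem:classical}(i).
By \eqref{eq:taylor}, $p+sy\in\Sigma$ for all $s\in\Z$. As $\pi_0(y)\ne0$, the
set $\pi(\Sigma)$ contains an infinite arithmetic progression. This
contradicts \eqref{eq:standing}.
\end{proof}

The next lemma is our main tool.

\begin{lemma}\label{lem:curve}
Let $Y$ be a visible subspace of dimension $13$ on which $C$ vanishes, and let
$q$ be a positive definite quadratic form on $Y$. Let $\gamma\in\Q[s]^M$ have
degree at most two, with $\gamma(0)\in\Sigma$. Suppose that $g,h\in\Q[s]$
satisfy $g(0)\ne0$,
\[
 F(\gamma(s))=g(s)h(s),\quad\text{and}\quad Q_{\gamma(s)}=g(s)q\ \text{ on }Y.
\]
Then $h(s)$ does not tend to $-\infty$ as $s\to+\infty$.
\end{lemma}

\begin{proof}
The expression $L_{\gamma(s)}(y)$ is a polynomial in $s$ of degree at most
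four, whose five coefficients are linear forms in $y$. They all vanish on a
subspace $Y'\se Y$ with $\dim Y'\gs8$. By \eqref{eq:taylor},
\begin{equation}\label{eq:split}
 F(\gamma(s)+y)=g(s)\big(h(s)+q(y)\big)\quad(y\in Y').
\end{equation}
Take $e_1,\ldots,e_5\in Y'\cap\Z^M$ and $D$ as in Lemma \ref{lem:squares}.

Suppose that $h(s)\to-\infty$. Since $\gamma(0)\in\Z^M$ and $h(0)=0$, there are
arbitrarily large integers $s$ for which $\gamma(s)\in\Z^M$ and $H=-h(s)/D$ is
a positive integer. For each integer $y_5\in[0,\sqrt H]$, Lagrange's theorem
gives integers $y_1,\ldots,y_4$ with $y_1^2+\cdots+y_5^2=H$. By
\eqref{eq:split},
\[
 \gamma(s)+y_1e_1+\cdots+y_5e_5\in\Sigma.
\]
As $Y$ is visible, these solutions have distinct images under $\pi$. There are
more than $\sqrt H$ images, and they lie within distance $O(\sqrt H)$ of
$\pi(\gamma(s))$, with an implied constant independent of $s$. Since $H$ can be
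arbitrarily large, this contradicts \eqref{eq:standing}.
\end{proof}

\section{Vanishing or irreducible cubic part}\label{sec:irr}

\begin{proposition}\label{prop:quadratic}
If $C=0$, then $\Sigma$ is flat.
\end{proposition}

\begin{proof}
We may assume that there is a point $p\in\Sigma$. By Lemma \ref{lem:definite},
after replacing $F$ by $-F$ if necessary, $Q$ is positive definite on a visible
subspace of dimension $13$. Apply Lemma \ref{lem:curve} with $q=Q$, $g=1$ and
$\gamma(s)=p+se$. It shows that $F(p+se)$ does not tend to $-\infty$ for any
$e$. As $Q\ne0$, Lemma \ref{lem:convex} gives a nonzero linear form which is
bounded on $\Sigma$.
\end{proof}

\begin{lemma}\label{lem:odd}
Suppose that $C(x)\ne0$, and that $C$ and $C_x$ both vanish on a visible
subspace $Y$ of dimension $14$. Then $\Sigma=\emptyset$.
\end{lemma}

\begin{proof}
Suppose that $p\in\Sigma$. By Lemma \ref{lem:definite}, we may assume that
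$Q_p$ is positive definite on a subspace $Y'\se Y$ of dimension $13$. Replacing
$x$ by $-x$ if necessary, we may also assume that $C(x)<0$. On $Y'$ we have
$Q_{p+sx}=Q_p+sC_x=Q_p$, while
\[
 F(p+sx)=C(x)s^3+O(s^2)\to-\infty.
\]
This contradicts Lemma \ref{lem:curve} with $g=1$.
\end{proof}

\begin{proposition}\label{prop:irreducible}
If $C$ is irreducible over $\Q$, then $\Sigma=\emptyset$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:classical}(ii), $C$ vanishes on a visible subspace $W$ of
dimension $172=12\cdot14+4$. Let $x_1,x_2$ be a basis of a plane as in Lemma
\ref{lem:classical}(iii). Apply Lemma \ref{lem:pencil} to the restrictions of
$C_{x_1}$ and $C_{x_2}$ to $W$. We obtain a nonzero vector
$x=\alpha x_1+\beta x_2$ such that $C_x$ vanishes on a subspace of $W$ of
dimension $14$. Since $C(x)\ne0$, Lemma \ref{lem:odd} applies.
\end{proof}

\section{Reducible cubic part}\label{sec:red}

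\begin{proposition}\label{prop:reducible}
If $C=\ell P$, where $\ell$ is a nonzero linear form and $P$ is a nonzero
quadratic form, then $\Sigma$ is flat.
\end{proposition}

The proof occupies the rest of this section.

\medskip\noindent\textbf{The choice of coordinates.}
Put $\Lambda=\ker\ell$. The form $C$ vanishes on $\Lambda$, and
$C_z=\ell(z)P$ on $\Lambda$. Since $d\gs173$, the space $\Lambda$ contains a
visible subspace of dimension $172$. By Lemma \ref{lem:pencil}, some nontrivial
combination of $P$ and $Q$ vanishes on a visible subspace $Y\se\Lambda$ of
dimension $14$.

If $P$ itself vanishes on $Y$, then $\Sigma=\emptyset$ by Lemma \ref{lem:odd}.
So we may assume that $Q+\lambda P$ vanishes on $Y$ for some $\lambda\in\Q$.
Let $B$ be the restriction of $Q+\lambda P$ to $\Lambda$, and put
$t=\ell-\lambda$. Then
\begin{equation}\label{eq:hessian}
 Q_z=B+t(z)P\ \text{ on }\Lambda,\quad\text{and}\quad B=0\ \text{ on }Y.
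\end{equation}
Choose $o,x\in\Q^M$ with $t(o)=0$ and $\ell(x)=1$, and use the coordinates
$z=o+tx+y$ with $y\in\Lambda$. We shall specify $x$ later. Write
\begin{equation}\label{eq:decomp}
 F=t\,\Phi(t,y)+G(y).
\end{equation}
Here $G(y)=F(o+y)$ has degree at most two and quadratic part $B$, while $\Phi$
has degree two and quadratic part $P(tx+y)$.

The points with $t=0$ lie in a hyperplane. So it suffices to show that
\[
 \Sigma^*=\{p\in\Sigma:\ t(p)\ne0\}
\]
is flat, and we may assume that it is nonempty. Apply Lemma \ref{lem:definite}
at a point of $\Sigma^*$. In view of \eqref{eq:hessian}, after shrinking $Y$
and changing the sign of $F$ if necessary, we have $\dim Y=13$ and $P$ is
positive definite on $Y$. Lemma \ref{lem:curve}, with $q=P$ and
$g(s)=t(\gamma(s))$, now gives the following statement.

\smallskip
\begin{itemize}
\item[$(*)$] \emph{If $\gamma$ is a polynomial curve of degree at most two with
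$\gamma(0)\in\Sigma^*$, and $F(\gamma(s))=t(\gamma(s))h(s)$ with $h\in\Q[s]$,
then $h(s)$ does not tend to $-\infty$ as $s\to+\infty$.}
\end{itemize}
\smallskip

Let $p=(t_0,y_0)\in\Sigma^*$, and put
\[
 k=\Phi(p)=-G(y_0)/t_0.
\]
By \eqref{eq:decomp}, we can apply $(*)$ to the following curves through $p$,
where $e\in\Lambda$ is arbitrary:
\begin{align}
 \gamma(s)&=(t_0,\ y_0+se), & h&=F(\gamma)/t_0;\label{eq:c1}\\
 \gamma(s)&=(t_0+s,\ y_0), & h&=\Phi(\gamma),\quad\text{if }k=0;\label{eq:c2}\\
 \gamma(s)&=(-G(y_0+se)/k,\ y_0+se), & h&=\Phi(\gamma)-k,
 \quad\text{if }k\ne0.\label{eq:c3}
\end{align}

\medskip\noindent\textbf{The first reduction.}
We claim that
\begin{equation}\label{eq:dichotomy}
 B=0\quad\text{or}\quad P\gs0\ \text{ on }\Q^M.
\end{equation}
Suppose not. The condition $P<0$ is open, so we can choose $x$ with
$\ell(x)=1$ and $P(x)<0$. Choose also $e\in\Lambda$ with $B(e)\ne0$, and take
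any $p\in\Sigma^*$. If $k=0$, then \eqref{eq:c2} gives $h(s)=P(x)s^2+O(s)$. If
$k\ne0$, then \eqref{eq:c3} gives
\[
 h(s)=\frac{P(x)B(e)^2}{k^2}s^4+O(s^3).
\]
Both possibilities contradict $(*)$. This proves \eqref{eq:dichotomy}.

Replacing $F,\ell,t,B$ by their negatives leaves $P$, \eqref{eq:hessian} and
\eqref{eq:dichotomy} unchanged. It therefore suffices to show that
\[
 \Sigma^+=\{p\in\Sigma:\ t(p)>0\}
\]
is flat. This is clear if the set $\mathcal T=t(\Sigma^+)$ is finite. So we
assume that $\mathcal T$ is infinite, and hence unbounded.

\medskip\noindent\textbf{Completing the squares.}
Let $\tau\in\mathcal T$. By $(*)$ and \eqref{eq:c1}, Lemma \ref{lem:convex}
applies to $y\mapsto F(\tau,y)$. Thus $B+\tau P\gs0$ on $\Lambda$, and
$F(\tau,\cdot)$ is invariant under the radical of this form. Letting
$\tau\to\infty$, we get $P\gs0$ on $\Lambda$.

Let $R$ be the radical of the restriction of $P$ to $\Lambda$, and put
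$Z=R\cap\rad B$. By \eqref{eq:hessian}, the derivative of $F$ along a vector of
$Z$ does not depend on $y$. It is a polynomial in $t$ vanishing on
$\mathcal T$, and hence it is zero. So $F$ is invariant under translations by
$Z$.

On $R$, the form $B$ agrees with the semidefinite form $B+\tau P$. Hence $B$ is
nonnegative on $R$ and vanishes there only on $Z$. Write $R=Z\oplus N$, so that
$B$ is positive definite on $N$. The $B$-orthogonal complement of $N$ in
$\Lambda$ contains $Z$, and we write it as $Z\oplus U$. Then
\[
 \Lambda=Z\oplus N\oplus U,
\]
and $P$ is positive definite on $U$. Note that $U\ne0$, because $P$ does not
vanish on $Y$. Note also that $N=0$ if $B=0$. We denote by $w$ and $u$ the
components of $y$ in $N$ and $U$, respectively.

For any choice of $x$, we have
\begin{equation}\label{eq:expanded}
 F=tP(y)+B(y)+2t^2P(x,y)+t\,l_1(y)+l_0(y)+f(t),
\end{equation}
where $l_0,l_1$ are linear forms on $\Lambda$ and $f\in\Q[t]$. The forms
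$P(x,\cdot)$, $l_0$ and $l_1$ vanish on $Z$, by the invariance of $F$. By
\eqref{eq:dichotomy}, $P(x,\cdot)$ also vanishes on $N$: either $N=0$, or $P$
is semidefinite on $\Q^M$ and zero on $N$. Adding a suitable vector of $U$ to
$x$, we can therefore make $P(x,\cdot)$ vanish on all of $\Lambda$.

Next, replacing $x$ by $x+w_1$ with $w_1\in N$ preserves this property and adds
$2B(w_1,\cdot)$ to $l_1$. So we can also make $l_1$ vanish on $N$. With this
choice of $x$, \eqref{eq:decomp} and \eqref{eq:expanded} give
\begin{align}
 \Phi&=P(u)+l_1(u)+\varphi(t),\qquad
 \varphi(t)=P(x)t^2+\kappa t+\kappa',\label{eq:Phi}\\
 G&=B(u)+l_0(u)+B(w)+l_0(w)+f(0),\label{eq:G}
\end{align}
where $\kappa,\kappa'\in\Q$.

\medskip\noindent\textbf{Bounding the quotient $k$.}
Below, $c_1,c_2,c_3$ are positive constants independent of the point
considered. As $B$ is positive definite on $N$, \eqref{eq:G} gives
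$G\gs-c_1(1+|u|^2)$. Hence at each point of $\Sigma^+$ we have
\begin{equation}\label{eq:kupper}
 k=\Phi=-G/t\ls c_1(1+|u|^2)/t.
\end{equation}
We may discard the points of $\Sigma^+$ at which $t$ is below any fixed bound,
since they form a flat set. As $P$ is positive definite on $U$, it then follows
from \eqref{eq:Phi} and \eqref{eq:kupper} that the remaining points satisfy
\begin{equation}\label{eq:ubound}
 c_2|u|^2+\varphi(t)\ls c_3.
\end{equation}

If $\varphi$ is bounded below for $t>0$, then $u$ is bounded, and $\Sigma^+$ is
flat because $U\ne0$. Assume now that $\varphi(t)\to-\infty$ as $t\to+\infty$.
Then $k\ne0$ at every point of $\Sigma^+$, by $(*)$ and \eqref{eq:c2}. We show
that $k$ is bounded on the remaining points.

\smallskip
\emph{Case 1.} $P(x)<0$.

By \eqref{eq:dichotomy} we have $B=0$, so $N=0$ and $G=O(1+|u|)$. By
\eqref{eq:ubound}, $|u|=O(t)$. Therefore $k=-G/t$ is bounded.

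\smallskip
\emph{Case 2.} $P(x)=0$ and $\kappa<0$.

By \eqref{eq:ubound}, $|u|^2=O(t)$. If $N=0$, then $G=O(t)$ and $k$ is bounded.
Suppose that $N\ne0$. By \eqref{eq:kupper}, $k$ is bounded above. If $k<0$ at
some point, consider the curve \eqref{eq:c3} through this point with
$0\ne e\in N$. Along this curve $u$ is constant and $t\to+\infty$, since
$B(e)>0$. So $h(s)\to-\infty$ by \eqref{eq:Phi}, contrary to $(*)$. Thus $k>0$,
and again $k$ is bounded.

\medskip\noindent\textbf{Completion of the proof.}
Since $k$ is the value of the polynomial $\Phi$, only finitely many values of
$k$ occur. Fix one of them, and put
\[
 \Psi_k(y)=P(u)+l_1(u)+\varphi\big(-G(y)/k\big)-k\quad(y\in\Lambda).
\]
Every point $(t,y)\in\Sigma^+$ with $\Phi(t,y)=k$ satisfies $\Psi_k(y)=0$. We
have $\deg\Psi_k\ls2$, because $G$ is affine in Case 1 and $\varphi$ is affine
in Case 2. The quadratic part of $\Psi_k$ is $P+P(x)l_0^2/k^2$ in Case 1, and
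$P-\kappa B/k$ in Case 2. In both cases it agrees with $P$ on
$Y\cap\ker l_0$, and so it is nonzero.

By $(*)$ and \eqref{eq:c3}, $\Psi_k$ satisfies the hypothesis of Lemma
\ref{lem:convex}. Hence some nonzero linear form in $y$ is bounded on the
points in question. Thus $\Sigma^+$ is a finite union of flat sets, and
Proposition \ref{prop:reducible} is proved.\qed

\section{Proofs of Theorems \ref{Th1.1} and \ref{Th1.2}}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{Th1.2}]
Let $d=b(172)+1$. Let $F$ be a polynomial of degree at most two in $M$
variables, let $\Sigma$ be its set of integer zeros, and let
$\pi:\Z^M\to\Z^n$ be an affine map with $\pi(\Sigma)$ sparse. We prove by
induction on $M$ that $\pi(\Sigma)$ lies in finitely many affine subspaces of
dimension less than $d$. The theorem is the case in which $\pi$ is the
projection $(a,z)\mapsto a$.

If $\operatorname{rank}\pi_0<d$, and in particular if $M<d$, there is nothing
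to prove. Otherwise \eqref{eq:standing} holds. A cubic form is zero, or
irreducible over $\Q$, or has a rational linear factor. So by Propositions
\ref{prop:quadratic}, \ref{prop:irreducible} and \ref{prop:reducible}, the set
$\Sigma$ lies in finitely many rational affine hyperplanes.

If one of these hyperplanes contains an integer point, then its integer points
form the image of an injective affine map $\iota:\Z^{M-1}\to\Z^M$. The
polynomial $F\circ\iota$ has degree at most three. The image of its integer
zeros under $\pi\circ\iota$ is a subset of $\pi(\Sigma)$, and hence is sparse.
Applying the induction hypothesis to each hyperplane completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1.1}]
An interval of length $2r$ contains $x^2$ for only $O(1+\sqrt r)$ integers $x$.
Hence every subset of $\Gamma_n$ is sparse. If $n\gs d$, then by Theorem
\ref{Th1.2} a cubic subset of $\Gamma_n$ lies in finitely many affine
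hyperplanes. Each of these contains at most $n$ points of $\Gamma_n$, since a
nonzero polynomial of degree at most $n$ has at most $n$ roots. So the subset
is finite.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{Cor1.1} and \ref{Cor1.2}]
The degree four suffices for every r.e.\ set by \cite{M70} and \cite{Sk}. By
Theorem \ref{Th1.1}, the degree three does not suffice for the recursive set
$\Gamma_n$. This set is the intersection of the $n-1$ cubic sets defined by
$a_{i+1}=a_1a_i$ $(1\ls i<n)$. This proves Corollary \ref{Cor1.1}.

For $A$ as in Corollary \ref{Cor1.2}, a ball of radius $r\gs2$ contains
$O((\log r)^n)$ points of $A^n$, so $A^n$ is sparse. As $A$ is infinite, no
nonzero polynomial vanishes on $A^n$. Therefore $A^n$ does not lie in finitely
many hyperplanes, and by Theorem \ref{Th1.2} it is not cubic.
\end{proof}

\begin{remark}\label{rem:N}
Theorem \ref{Th1.2} fails if the variables range over $\N$. Let
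$\theta=\sqrt[3]2$, and let
\[
 \mathcal N(x,y,z)=x^3+2y^3+4z^3-6xyz
\]
be the norm of $x+y\theta+z\theta^2$. By the inequality of arithmetic and
geometric means, $\mathcal N(x+1,y,z)$ is a positive integer for all
$x,y,z\in\N$. Hence, over $\N$, the single cubic equation
\[
 \sum_{i=1}^n\mathcal N(a_i+1,y_i,z_i)=n
\]
says that each $a_i+1+y_i\theta+z_i\theta^2$ is a power of the fundamental unit
$1+\theta+\theta^2$ of $\Z[\theta]$. It defines $A^n$ for an infinite set $A$
of geometric growth, and by Corollary \ref{Cor1.2} this set is not cubic over
$\Z$ when $n\gs d$. We do not know whether $\Gamma_n\cap\N^n$ can be defined
for every $n$ by a cubic equation with unknowns in $\N$.
\end{remark}

\end{document}
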